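# Exponential decay of correlations in two-dimensional Bose gases of several species

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-particle density matrix of a two-dimensional Bose gas of $N\ge2$ species, with a smooth repulsive interaction that does not depend on the species, decays exponentially at every positive temperature and every chemical potential, uniformly in the volume. The interaction need not be weak, and the gas need not be dilute. The lengths of the Feynman cycles have exponential tails, and the superfluid density vanishes. This proves a conjecture of Fröhlich, Knowles, Schlein and Sohinger, which is the counterpart for the Bose gas of Polyakov's prediction of mass generation. The proof has three ingredients: (a) a nonabelian Ward identity that trades a rotation for a small quadratic form in the currents, (b) a locality estimate in imaginary time that makes the Cauchy–Schwarz inequality available for these currents, and (c) a coarse-graining of Feynman cycles that turns rapid decay into exponential decay.

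## 1. Introduction

### 1.1. Continuous symmetries in two dimensions

In two dimensions, thermal fluctuations prevent the breaking of a continuous internal symmetry. For Bose gases this is Hohenberg's theorem [13]. For classical and quantum lattice systems, complex rotations give power-law upper bounds on correlations [18, 14]. When the symmetry group is $U(1)$, nothing better holds in general: Fröhlich and Spencer [10] proved that the XY model has a Berezinskii–Kosterlitz–Thouless phase, in which correlations also obey a power-law lower bound.

For nonabelian groups, Polyakov [25] predicted in 1975 that correlations decay exponentially at all positive temperatures. For the classical $O(n)$ lattice models with $n\ge3$, this was proved in 2026 by OpenAI [21], and then in a different way by Ding, Huang and Yang [7]. Oshikawa [22] obtained decay faster than any power for the classical $RP^2$ model.

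### 1.2. Bose gases of several species

Fröhlich, Knowles, Schlein and Sohinger [9] derived the complex $\phi^4_2$ theory from a Bose gas in a box, and observed that $N$ species of bosons correspond to a field with $O(2N)$ symmetry. Later derivations of $\phi^4$ theories include [20, 5, 16]. From this correspondence and Polyakov's prediction, they conjectured [9, Section 1.3, item 3] that planar Bose gases of several species have rapidly decaying correlations, whatever the temperature and the density.

In this paper we prove the conjecture, with exponential decay, for smooth repulsive interactions. For negative chemical potential, exponential decay follows by comparison with the ideal gas. This is the basis of the bound of Seiringer and Ueltschi [27] on the critical temperature. The problem is therefore to treat positive chemical potentials and low temperatures, where a gas of one species is expected to be superfluid. We know of no earlier result on mass generation for a quantum gas in this regime.

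The classical theorems do not apply, because the functional integral of a Bose gas has a complex weight. We recover the positivity that we need by showing that currents supported far from each other are almost insensitive to their positions in imaginary time.

Several ideas are borrowed. Local Ward identities were used to study decay of correlations by Aizenman and Simon [1], and the use of many nested annuli goes back to [18]. Hastings [12] combined Lieb–Robinson bounds with the gap in the Matsubara frequencies. The coarse-graining in Section 4.2 is in the spirit of results on detecting a path in noise [2, 3]. We have not compared our argument in detail with those of [21, 7, 22]. The classical version of the identity in Section 5.3 may well be close to arguments found there, and we claim no priority for it.

### 1.3. Outlook

The following questions are not answered here.

1. Our constants are not uniform in the field theory limit of [9]. We therefore do not obtain a mass gap for the $O(2N)$-symmetric $\phi^4_2$ theory.
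2. Smoothness of the potential is used in Appendix B, so hard cores are not covered.
3. We give no useful estimate of the correlation length, which should be exponentially large at low temperature.
4. We expect the method to apply to the quantum Heisenberg models, for which Appendix B would be unnecessary.

## 2. Setup and results

### 2.1. Quantum many-body system

Let $\Lambda=(\mathbb R/L\mathbb Z)^2$, with distance $|x-y|$. Let $\mathcal F$ be the bosonic Fock space over $L^2(\Lambda;\mathbb C^N)$, with annihilation operators $a_\alpha(x)$, $1\le\alpha\le N$. We write $\mathrm d\Gamma$ and $\Gamma$ for second quantization, and $\mathcal N(O)=\mathrm d\Gamma(1_O)$ for the number of particles in $O\subset\Lambda$.

Throughout, $v\in C_c^\infty(\mathbb R^2)$ is even and nonnegative, with $v(0)>0$. We use the same letter for its periodization. For $\mu\in\mathbb R$, set
$$H=\mathrm d\Gamma(-\Delta/2-\mu)+\sum_{i<j}v(x_i-x_j).$$
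All pairs of particles interact in the same way, so $H$ is $U(N)$-invariant. The Gibbs state is $\langle\cdot\rangle=Z^{-1}\operatorname{Tr}(\,\cdot\,e^{-\beta H})$. The partition function $Z$ is finite because $v$ is superstable. Rescaling lengths by $\sqrt\beta$ preserves the assumptions, so **we set $\beta=1$**, and we assume $L\ge1$. The one-particle density matrix is
$$\gamma(x,y)=\sum_\alpha\langle a_\alpha^*(y)a_\alpha(x)\rangle .$$

### 2.2. Feynman cycles

We recall the Feynman–Kac representation [11]. Let $\mathbb W^t_{xy}$ be the Wiener measure on paths from $x$ to $y$ of duration $t$, whose total mass is the heat kernel $p_t(x-y)$. A path $\omega$ of integer duration $t$ consists of the *strands* $s\mapsto\omega(j+s)$, where $s\in[0,1]$ and $0\le j<t$. Their starting points are its *vertices*.

For a family $\mathcal X$ of paths, $V(\mathcal X)$ is the integral over $s\in[0,1]$ of the sum of $v$ over all pairs of strands. We write $V(\omega,\mathcal X)$ for the same expression with one strand in $\omega$ and one in $\mathcal X$.

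Consider families of loops, each loop carrying a colour $\alpha\in\{1,\dots,N\}$, with the Poisson weights of intensity $\sum_t t^{-1}e^{\mu t}\int dx\,\mathbb W^t_{xx}$ for each colour. Multiplying by $e^{-V(\mathcal X)}$ gives a measure of total mass $Z$. We denote the normalized measure by $\mathbb P$. The coloured vertices have the law of the particles in the Gibbs state, and
$$\gamma=\sum_{t\ge1}\gamma_t,\qquad \gamma_t(x,y)=Ne^{\mu t}\int\mathbb W^t_{xy}(d\omega)\,\mathbb E\big[e^{-V(\omega)-V(\omega,\mathcal X)}\big].\tag{2.1}$$
In particular, $\gamma_t(x,x)$ is the density of particles in cycles of length $t$.

### 2.3. Results

**Theorem 2.1.** *Let $N\ge2$ and $\mu\in\mathbb R$. There are $C,c>0$, depending only on $N,v,\mu$, such that for all $L\ge1$, all $x,y\in\Lambda$ and all $t\ge1$,*
$$0\le\gamma(x,y)\le Ce^{-c|x-y|},\qquad \gamma_t(x,y)\le Ce^{-ct}.$$

Since $v$ and $\mu$ are arbitrary, this covers every positive temperature. The bounds pass to any thermodynamic limit.

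Let $\sigma=\operatorname{diag}(1,-1,0,\dots,0)$. Partition $\Lambda$ into congruent squares of side in $[1,2]$, called *cells*. Let $\mathcal W\in\mathbb Z^2$ be the total winding number of the loops around the torus. The superfluid density is proportional to $\mathbb E|\mathcal W|^2$ [24].

**Corollary 2.2.** *Under the same assumptions, the following hold with constants independent of $L$.*

1. *The eigenvalues of $\gamma$ are at most $C$.*
2. *For cells $Q,Q'$ at distance $d\ge1$, we have $0\le\langle\mathrm d\Gamma(1_Q\sigma)\,\mathrm d\Gamma(1_{Q'}\sigma)\rangle\le Ce^{-cd}$.*
3. *$\mathbb E|\mathcal W|^2\le Ce^{-cL}$.*

**Remark 2.3.** The theorem says nothing about density correlations. In particular, it does not exclude phase transitions that leave the species symmetry intact.

## 3. Structure of the proof

The constants $C,c>0$ may depend on $N,v,\mu$, but never on $L$. Further dependence is indicated by subscripts. We write $D_r$ for the disc of radius $r$ around a centre that will be clear from the context.

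We shall add external potentials $w=\operatorname{diag}(w_1,\dots,w_N)$. The superscript $w$ refers to the Hamiltonian $H-\mathrm d\Gamma(w)$. In (2.1), a path of colour $\alpha$ then acquires the factor $e^{w_\alpha(\omega)}$, where $f(\omega):=\int f(\omega(s))\,ds$. The following bounds are proved in Appendix A.

**Lemma 3.1.** *Let $w,w'$ be measurable, with $|w_\alpha|,|w'_\alpha|\le4$, and let $Q$ be a cell.*

1. *$\sup_{x,y}\gamma^w(x,y)\le C$.*
2. *$|\log Z^w-\log Z^{w'}|\le C\int|w-w'|$.*
3. *If $|w_\alpha|\le3$, then $\langle e^{c\mathcal N(Q)}\rangle^w\le C$.*
4. *Under $\mathbb P^w$, the expected number of strands that start in $Q$ and have diameter at least $r$ is at most $Ce^{-cr^2}$.*

A *Zeeman field* is a smooth function $b:\Lambda\to[0,1]$, and the subscript $b$ refers to $w=b\sigma$. All Zeeman fields used below have derivatives of each order bounded by fixed constants. We assume such bounds without further mention.

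On the first two species, let $\tau_1,\tau_2,\tau_3$ be $-i/2$ times the Pauli matrices $\sigma_y,\sigma_z,\sigma_x$, and extend them by zero. Then $[\tau_1,\tau_2]=\tau_3$ and cyclically, and conjugation by $e^{\pi\tau_3}$ maps $\sigma$ to $-\sigma$. Put $X^\theta=\Gamma(e^{\theta\tau_3})X\Gamma(e^{\theta\tau_3})^*$. An operator is *localized* in $O$ if it acts only on the Fock space over $L^2(O;\mathbb C^N)$.

The proof has three steps.

**Step 1.** We show that the symmetry is restored locally, faster than any power, whatever the Zeeman field far away.

**Step 2.** We deduce that the free energy responds quadratically to an arbitrary Zeeman field.

**Step 3.** We detect a long cycle by a weak field supported on a thin tube around it.

The first two steps are the following propositions.

**Proposition 3.2.** *Let $1\le R\le L/4$, and let the Zeeman field $b$ vanish on $D_R$. Let $X$ be localized in $D_{\sqrt R}$ and $Y$ in the complement of $D_R$, with $\|X\|,\|Y\|\le1$. Then for all $\theta$ and $p$,*
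$$|\langle X^\theta Y\rangle_b-\langle XY\rangle_b|\le C_pR^{-p}.$$

**Proposition 3.3.** *If $0\le b\le\eta\le1$ and the support of $b$ meets at most $k$ cells, then $\log(Z_b/Z)\le C\eta^2k$.*

Section 4 carries out Steps 2 and 3, assuming Proposition 3.2. That proposition is proved in Section 5.

## 4. Proof of Proposition 3.3 and Theorem 2.1

### 4.1. Response to a Zeeman field

Under $\mathbb P_b$, the colours of the loops are independent given the paths. Let $s(\omega)\in\{1,-1,0\}$ be the entry of $\sigma$ for the colour of $\omega$. Summing over colours gives a loop the weight $N-2+2\cosh b(\omega)\ge N$. Conditionally on the paths,
$$0\le\mathbb E_b\,s(\omega)\le\min\{1,b(\omega)\},\qquad \mathbb E_b\,s(\omega)^2\ge2/N.\tag{4.1}$$

Fix a cell $Q$, and centre all discs at its midpoint. Let $\mathsf r$ be the largest distance from the midpoint to a vertex of a loop that has a vertex in $Q$, with $\mathsf r=0$ if there is no such loop.

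**Lemma 4.1.** *If $0\le b\le\eta\le1$ and $1\le r\le\eta^{-1/2}$, then $\mathbb P_b(\mathsf r\ge r)\le C_pr^{-p}$ for all $p$.*

*Proof.* We may assume that $r$ is large and that $r\le L$. Put $R=r/4$. Let $b'$ be $b$ times a smooth cutoff that vanishes on $D_R$ and equals one outside $D_{2R}$. Then $\int(b-b')\le C$. By Lemma 3.1(2), the density of $\mathbb P_b$ with respect to $\mathbb P_{b'}$ has second moment
$$Z^{(2b-b')\sigma}Z_{b'}/Z_b^2\le C.$$
By Cauchy–Schwarz, it suffices to prove the claim for $b'$.

Let $O=D_r\setminus D_{r/2}$. If $\mathsf r\ge r$, then either some loop has vertices in both $Q$ and $O$, or some strand starting in $D_{r/2}$ has diameter at least $r/2$. The second event is controlled by Lemma 3.1(4). By (4.1), the first has probability at most $\frac N2\langle XY\rangle_{b'}$, where
$$X=\mathrm d\Gamma(1_Q\sigma),\qquad Y=\mathrm d\Gamma(1_O\sigma).$$
Multiply $X$ by $1(\mathcal N(Q)\le r)$ and $Y$ by $1(\mathcal N(O)\le r^3)$. By Lemma 3.1(3), this changes the expectation by at most $Ce^{-cr}$. The truncated operators have norms at most $r$ and $r^3$, and $X^\pi=-X$. The claim follows from Proposition 3.2. ∎

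*Proof of Proposition 3.3.* A loop with a vertex in $Q$ has duration at most the number of vertices in the closed disc $\overline D_{\mathsf r}$. Hence (4.1) gives
$$\langle\mathrm d\Gamma(1_Q\sigma)\rangle_b\le\mathbb E_b\big[\mathcal N(Q)\min\{1,\eta\,\mathcal N(\overline D_{\mathsf r})\}\big].$$
Split the expectation according to the dyadic size $r$ of $\mathsf r$, up to $\eta^{-1/2}$. By Cauchy–Schwarz, Lemma 3.1(3) and Lemma 4.1 with $p=6$, it is at most
$$C\eta\sum_{r\text{ dyadic}}r^2r^{-3}+C\eta^{3/2}\le C\eta .$$
The same bound holds for the fields $ub$ with $0\le u\le1$. The density of $\sigma$ is nonnegative by (4.1), so
$$\frac{d}{du}\log Z_{ub}=\langle\mathrm d\Gamma(b\sigma)\rangle_{ub}\le\eta\cdot C\eta k.\qquad∎$$

### 4.2. Coarse-graining of paths

We lift paths to $\mathbb R^2$. For a path of duration $t$, let $\mathcal E(\omega)$ be the sum of the squared diameters of its strands. The next lemma says that, on a suitable time scale, a path with $\mathcal E\le Kt$ mostly follows a polygon.

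**Lemma 4.2.** *Let $K\ge1$ and $0<\delta<1$. Let $I\ge16K/\delta^2$ and $T_0\ge1/\delta$ be integers, and set $T_i=T_0I^i$. Let $t\ge T_I$, $t'=T_I\lfloor t/T_I\rfloor$, and $\mathcal E(\omega)\le Kt$. Then there is $T\in\{T_1,\dots,T_I\}$ with the following property, where $k=t'/T$. There is a polygon with $k$ sides, starting at $\omega(0)$, with corners in $\omega(0)+\delta T\mathbb Z^2$ and length at most $C_KkT$, such that $\omega$ spends time at least $kT/2$ within distance $2\delta T$ of it.*

*Proof.* Let $\omega^i$ be the linear interpolation of $\omega|_{[0,t']}$ at the multiples of $T_i$. The velocity $\dot\omega^{i+1}$ is a block average of $\dot\omega^i$. Therefore
$$\sum_{i<I}\int|\dot\omega^i-\dot\omega^{i+1}|^2\le\int|\dot\omega^0|^2\le Kt.$$
Choose $i$ for which the summand is at most $Kt/I$, and put $T=T_{i+1}$. Summing over the $k$ time blocks $B$ of length $T$, Cauchy–Schwarz gives
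$$\sum_B\sup_B|\omega^i-\omega^{i+1}|^2\le\frac{TKt}I,\qquad\sum_B\sup_B|\omega-\omega^i|^2\le T_iKt=\frac{TKt}I.$$
Since $t\le2kT$, we obtain
$$\sum_B\sup_B|\omega-\omega^{i+1}|^2\le8KkT^2/I\le k\delta^2T^2/2.$$
Thus $|\omega-\omega^{i+1}|\le\delta T$ on at least half of the blocks. The length of $\omega^{i+1}$ is at most $(t'Kt)^{1/2}\le C_KkT$. Rounding its corners to the lattice gives the polygon. ∎

### 4.3. Exponential decay

*Proof of Theorem 2.1.* The squared diameter of a Brownian strand has an exponential moment. Using $V\ge0$ in (2.1), we can therefore fix $K$ so that paths with $\mathcal E>Kt$ contribute at most $Ce^{-t}$ to $\gamma_t(x,y)$.

To the remaining paths we apply Lemma 4.2, with $\delta$ to be chosen. For each $T$ there are at most $(C/\delta)^{2k}$ possible polygons. Fix one, and let $S\subset\Lambda$ be the image of its $2\delta T$-neighbourhood. Let $\eta=a/(\delta T)$, with $0<a\le1$ to be chosen. Take a Zeeman field $b\le\eta$ that equals $\eta$ on $S$ and is supported within distance one of $S$. Its support meets at most $C\delta kT^2$ cells.

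Let $\gamma_{t,S}$ be the contribution to $\gamma_t(x,y)$ of paths that spend time at least $kT/2$ in $S$. Turning on $b$ increases the weight of every loop. It multiplies the weight of such an open path, if its colour is $1$, by at least $e^{\eta kT/2}$. By Lemma 3.1(1) and Proposition 3.3,
$$\gamma_{t,S}\le Ne^{-\eta kT/2}\,\frac{Z_b}Z\,\gamma_b(x,y)\le C\exp\Big(-\frac{ak}{2\delta}+\frac{C_1a^2k}\delta\Big).$$
Here $C_1$ does not depend on $a$ or $\delta$. Choose $a\le1/(4C_1)$. Then choose $\delta$ so small that $(C/\delta)^2e^{-a/(4\delta)}\le e^{-1}$. This fixes $I$ and $T_0$. Since $k\ge t/(2T_I)$, summing over $T$ and over the polygons gives $\gamma_t\le Ce^{-ct}$ for $t\ge T_I$. For smaller $t$, this bound follows from Lemma 3.1(1).

Finally, (2.1) gives $\gamma_t(x,y)\le Ce^{|\mu|t-c|x-y|^2/t}$. We use this for $t\le c'|x-y|$ with $c'$ small, and the previous bound for larger $t$. Summing over $t$ completes the proof. ∎

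*Proof of Corollary 2.2.* Part (1) follows from Schur's test.

Loops through $x$ of duration $t$, whose lift has diameter at least $d$, have total weight at most
$$C\min\{e^{-ct},e^{|\mu|t-cd^2/t}\}.$$
Multiplied by $t$ and summed over $t$, this is at most $Ce^{-cd}$. The expectation in (2) equals $2/N$ times the expected number of pairs of vertices in $Q\times Q'$ that lie on a common loop. This proves (2).

The same estimate gives $\mathbb P(\mathcal W\ne0)\le CL^2e^{-cL}$. Applying (5.2) below to a constant scalar gauge field gives $\mathbb Ee^{\xi\cdot\mathcal W}\le C$ for $|\xi|\le c$. Part (3) follows by Cauchy–Schwarz. ∎

## 5. Proof of Proposition 3.2

### 5.1. Gauge fields

Let $A$ be a smooth vector field on $\Lambda$ with values in the $N\times N$ matrices. Let $H[A]$ be obtained from $H-\mathrm d\Gamma(b\sigma)$ by replacing $\Delta$ with $(\nabla+A)^2$. We call $A$ *real* if its components are anti-Hermitian. In that case $H[A]$ is self-adjoint. Set
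$$U[A]=Z_b^{-1/2}e^{-H[A]/2}.$$

For real $A$, each loop in the Feynman–Kac formula carries the trace of a time-ordered product of unitary parallel transports and of factors $e^{b\sigma\,ds}$. By Horn's inequalities for the singular values of a product [4], and because $b\ge0$, this trace has modulus at most $\operatorname{tr}e^{b(\omega)\sigma}$. The matrix carried by an open path has norm at most $e^{b(\omega)}$. Thus
$$\text{all path weights for real }A\text{ are bounded in modulus by those for }A=0.\tag{5.1}$$

Now let $A=A'+iA''$, with $A',A''$ real and $|A''|\le1$. Then $\operatorname{Re}H[A]\ge H[A']-\mathrm d\Gamma(|A''|^2)$. Lemma A.1, the bound (5.1) and Lemma 3.1(2) give the Hilbert–Schmidt estimate
$$\|U[A]\|_2^2\le Z_b^{-1}\operatorname{Tr}e^{-H[A']+\mathrm d\Gamma(|A''|^2)}\le\exp\big(C\|A''\|_{L^2}^2\big).\tag{5.2}$$
In each sector of fixed particle number, $U[A]$ is holomorphic in $A$. By (5.2), it is therefore holomorphic in Hilbert–Schmidt norm.

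Let $W$ be either $1$ or $X^\theta Y$, and define
$$K_W(A,B)=\operatorname{Tr}\big(W\,U[A]\,U[B]\big).$$
Let $g:\Lambda\to SU(N)$ be smooth and equal to $1$ outside $D_R$, and put $A^g=g^{-1}Ag+g^{-1}\nabla g$. Since $b=0$ on $D_R$, we have $H[A^g]=\Gamma(g)^*H[A]\Gamma(g)$. Hence
$$K_W(A^g,B^g)=K_{\Gamma(g)W\Gamma(g)^*}(A,B).\tag{5.3}$$

### 5.2. Derivatives in nested annuli

Fix $p$. We shall choose a large integer $J$, depending on $p$. We may then assume that $R$ is large, depending on $J$. Constants without a subscript are independent of $J$. A quantity is *negligible* if it is at most $C_{q,J}R^{-q}$ for every $q$.

Centre the discs at the origin, and let $\mathbb A=\{1<|x|<4\}$. Put $\ell_j=8^j\sqrt R$ for $1\le j\le n$, where $n$ is the largest integer with $8\ell_n\le R$. Thus
$$c\log R\le n\le\log R.$$
The annuli $\ell_j\mathbb A$ are at distance at least $\sqrt R$ from each other, from $D_{\sqrt R}$, and from the complement of $D_R$.

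A *test field* is a smooth vector field $a$, compactly supported in $\mathbb A$, with values in the real span of $\tau_1,\tau_2,\tau_3$. Its copy in the $j$-th annulus is $\ell_j^{-1}a(\cdot/\ell_j)$, which has the same $L^2$-norm. We use only finitely many test fields, and they depend only on $J$.

Let $\partial^1_a$ and $\partial^2_a$ be the derivatives in the direction $a$ with respect to $A$ and $B$, respectively. Put $\partial_a=\partial_a^1+\partial_a^2$. If $P$ is a polynomial in these derivatives, $PK_W$ is always evaluated at $A=B=0$. A *monomial* is a product of derivatives $\partial^1_a,\partial^2_a$ along copies of test fields of unit $L^2$-norm, with at most four factors in each annulus.

For a monomial, consider $K_W$ as a function of the coefficients of its fields, on the polydisc of radius $2$. There $\|A\|_{L^2}^2+\|B\|_{L^2}^2\le Cn$, and the fields are uniformly small when $R$ is large. By (5.2) and Cauchy's estimate,
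$$|PK_W|\le C^n\qquad\text{for every monomial }P.\tag{5.4}$$

The *size* of a polynomial on $\mathbb A$ is the infimum of the sum of the absolute values of its coefficients, over all representations in terms of test fields of unit norm. Size is submultiplicative. We write $P_j$ for the copy of $P$ in the $j$-th annulus. If $P$ has degree at most four and size at most $\epsilon$, then (5.4) gives
$$\Big|\prod_jP_j\,K_W\Big|\le(C\epsilon)^n.\tag{5.5}$$

The following lemma is proved in Section 5.5.

**Lemma 5.1.** *Let $\partial^1_aP$ be a monomial. Suppose that the support of $a$ is at distance at least $c_J\sqrt R$ from the supports of all fields in $P$. Then $(\partial^1_a-\partial^2_a)PK_W$ is negligible, uniformly in the monomial and in $W$.*

So in this situation $\partial^1_a$, $\partial^2_a$ and $\frac12\partial_a$ are interchangeable. Since $C_J^n$ is a power of $R$, a sum of $C_J^n$ such errors is still negligible.

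### 5.3. The Ward identity

Let $f$ be smooth and compactly supported in $D_R$, with values in the span of the $\tau$'s. Suppose that $\Gamma(e^{uf})$ commutes with $W$ for all $u$. Differentiate (5.3) with $g=e^{uf}$ at $u=0$, and then apply $P$. This gives
$$\partial_{\nabla f}P\equiv-[P,f].\tag{5.6}$$
Here $\equiv$ means that the two sides agree on $K_W$, and $P\mapsto[P,f]$ is the derivation that replaces one field $a$ at a time by $[a,f]$. If $f$ is supported in one annulus, derivatives in the other annuli are unaffected. We may therefore compute on $\mathbb A$.

For a finite sum $k(x,y)=\sum_ia_i(x)\otimes a'_i(y)$ of products of smooth real vector fields compactly supported in $\mathbb A$, set
$$[k]_{\alpha\beta}=\sum_i\partial_{a_i\tau_\alpha}\partial_{a'_i\tau_\beta}.$$
By the singular value decomposition, its size is at most $C\|k\|_{\rm tr}$, where $\|\cdot\|_{\rm tr}$ is the trace norm of the integral operator.

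Fix a smooth function $h$ with $h=1$ for $|x|\le2$ and $h=0$ for $|x|\ge3$. Let $E=\partial_{\nabla h\,\tau_3}$. We want to represent $E$ by a second-order operator with a small kernel.

*The kernel.* Let $\chi\ge0$ be smooth and supported in the unit disc, with $\sum_{k\in\mathbb Z^2}\chi(\cdot-k)=1$. For $1\le i\le J$, put $r_i=2^{-i}/100$ and
$$\zeta_i(x,y)=\sum_{|k-k'|\le10}\chi(x/r_i-k)\,\chi(y/r_i-k'),\qquad M_i(x,y)=(h(y)-h(x))\,\zeta_i(x,y).$$
Then $\zeta_i=1$ for $|x-y|\le8r_i$ and $\zeta_i=0$ for $|x-y|\ge12r_i$. Define
$$m_i=\nabla_x\nabla_yM_i,\qquad M=\frac1J\sum_iM_i,\qquad m=\nabla_x\nabla_yM.$$
The function $M$ is antisymmetric. It is a finite sum $\sum\varphi(x)\psi(y)$ with $\varphi,\psi\in C_c^\infty(\mathbb A)$, and
$$\sum\varphi\psi=0,\qquad\sum\varphi\nabla\psi=\nabla h.\tag{5.7}$$
The kernel $m_i$ is supported in $8r_i\le|x-y|\le12r_i$ and bounded by $C/r_i$. These supports are disjoint, so
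$$\|m\|_{L^2}^2\le C/J.\tag{5.8}$$
Set $\mathcal D=[m]_{12}$ and $\mathcal C=J^{-2}\sum_i[M_im_i]_{33}$.

**Lemma 5.2.** *We have $\mathcal D\equiv E$ and $\mathcal D^2\equiv E^2+\mathcal C$. The size of $\mathcal C$ is at most $C/J$.*

*Proof.* Apply (5.6) with $f=\varphi\tau_1$ and then with $f=\psi\tau_2$. This gives
$$\partial_{\nabla\varphi\,\tau_1}\partial_{\nabla\psi\,\tau_2}P\equiv\partial_{\varphi\nabla\psi\,\tau_3}P+[[P,\varphi\tau_1],\psi\tau_2].$$
Summing and using (5.7), we obtain
$$\mathcal DP\equiv EP+\sum[[P,\varphi\tau_1],\psi\tau_2].\tag{5.9}$$
For $P=1$ this reads $\mathcal D\equiv E$. For $P=E$ the double bracket vanishes, because $[[\tau_3,\tau_1],\tau_2]=0$. Hence $\mathcal DE\equiv E^2$.

For $P=\mathcal D=\sum\partial_{\nabla\varphi'\tau_1}\partial_{\nabla\psi'\tau_2}$, the double bracket equals
$$\sum\big(-\partial_{\psi\nabla\varphi'\tau_3}\,\partial_{\varphi\nabla\psi'\tau_3}+\partial_{\nabla\varphi'\tau_1}\,\partial_{\varphi\psi\nabla\psi'\tau_1}\big).$$
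The second term sums to zero by (5.7). The first has the kernel $-M(y,x)m(x,y)=M(x,y)m(x,y)$. Thus
$$\mathcal D^2\equiv E^2+[Mm]_{33}.$$

It remains to remove the terms $M_im_{i'}$ with $i\ne i'$. If $i>i'$, the two factors have disjoint supports. If $i<i'$, we write
$$M_im_{i'}=\nabla_x(M_i\nabla_yM_{i'})-\nabla_y(M_{i'}\nabla_xM_i)+M_{i'}m_i.$$
The last term vanishes. The gradient terms do not contribute, because $\partial_{\nabla\varphi\,\tau_3}\partial_{a\tau_3}\equiv0$ by (5.6). Hence $[Mm]_{33}\equiv\mathcal C$.

Finally, each kernel $\chi(x/r_i-k)M_im_i$ has bounded rank. It is bounded by $C$ and supported in a product of two discs of radius $Cr_i$, so its trace norm is at most $Cr_i^2$. At most $Cr_i^{-2}$ of these kernels are nonzero. Therefore $\|M_im_i\|_{\rm tr}\le C$. ∎

*Near and far terms.* Let $r_0>0$ be small, depending on $J$, and put $\chi_k=\chi(\cdot/r_0-k)$. Define
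$$m_{kk'}(x,y)=\chi_k(x)\,m(x,y)\,\chi_{k'}(y),\qquad\mathcal D_{kk'}=\tfrac12\big([m_{kk'}]_{12}-[m_{kk'}]_{21}\big).$$
By antisymmetry, $\mathcal D=\sum\mathcal D_{kk'}$. Each $\mathcal D_{kk'}$ is invariant under constant rotations $e^{\theta\tau_3}$ of its fields.

Write $k\sim l$ if $|k-l|\le3$. Otherwise the supports of $\chi_k$ and $\chi_l$ are at distance at least $r_0$. Since $m$ vanishes near the diagonal, for small $r_0$ we have $m_{kk'}=0$ unless $|k-k'|>6$.

The kernel $m$ is smooth and has finite rank. Freezing the localized variables at the points $r_0k$ and $r_0k'$ therefore gives
$$\|\chi_k(x)m\|_{\rm tr}\le Cr_0\|m(r_0k,\cdot)\|_{L^2}+C_Jr_0^2,\qquad\|m_{kk'}\|_{\rm tr}\le Cr_0^2|m(r_0k,r_0k')|+C_Jr_0^3.$$
By (5.8) and convergence of Riemann sums, we can fix $r_0$ so that
$$\sum_k\|\chi_k(x)m\|_{\rm tr}^2+\sum_{k,k'}\|m_{kk'}\|_{\rm tr}^2\le C/J.\tag{5.10}$$

Let $\mathcal D^1$ and $\mathcal D^2_*$ be obtained from $\mathcal D$ by replacing $\partial$ with $\partial^1$ and $\partial^2$, respectively. (The star distinguishes the latter from the square of $\mathcal D$.) Expand the two products as sums over $k,k',l,l'$, and split them as
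$$\mathcal D^2=\mathcal A+\mathcal B,\qquad\mathcal D^1\mathcal D^2_*=\mathcal A'+\mathcal B'.$$
Here $\mathcal A$ and $\mathcal A'$ collect the terms in which none of the four relations $k\sim l$, $k\sim l'$, $k'\sim l$, $k'\sim l'$ holds.

**Lemma 5.3.** *The sizes of $\mathcal B$ and $\mathcal B'$ are at most $C/J$.*

*Proof.* In a nonzero term, two of the four relations can hold together only if they involve disjoint pairs of indices. By inclusion–exclusion, $\mathcal B$ is thus a signed sum of four sums with one relation imposed and two sums with two relations imposed. These have the forms
$$\sum_{k\sim l}\Big(\sum_{k'}\mathcal D_{kk'}\Big)\Big(\sum_{l'}\mathcal D_{ll'}\Big)\qquad\text{and}\qquad\sum_{k\sim l,\ k'\sim l'}\mathcal D_{kk'}\mathcal D_{ll'}.$$
By Cauchy–Schwarz, their sizes are bounded by a constant times the two sums in (5.10). The proof for $\mathcal B'$ is the same. ∎

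### 5.4. Conclusion of the proof

Let $\Phi(\theta)=\langle X^\theta Y\rangle_b$, $W=X^\theta Y$, and $h_j=h(\cdot/\ell_j)$. Apply (5.3) at $A=B=0$, with $g=\exp(\sum_ju_jh_j\tau_3)$. The right-hand side is $\Phi(\theta+\sum_ju_j)$. Differentiating in each $u_j$ and using Lemma 5.2, we find
$$\Phi^{(n)}(\theta)=\prod_jE_j\,K_W=\prod_j\mathcal D_j\,K_W.$$

Expand each $\mathcal D_j$ into the operators $\mathcal D_{kk'}$. In each resulting term, all $2n$ fields are far from each other. By Lemma 5.1, we may replace every $\partial$ by $2\partial^1$. Let $\Psi$ be the result of applying $\prod_j\mathcal D_j^1$ to $U[A]$ at $A=0$. Up to a negligible error,
$$|\Phi^{(n)}(\theta)|\le4^n\,|\operatorname{Tr}(W\Psi U[0])|\le4^n\|\Psi\|_2.\tag{5.11}$$

The operator $\Psi$ is self-adjoint, because all fields and coefficients are real. Therefore
$$\|\Psi\|_2^2=\prod_j(\mathcal A'_j+\mathcal B'_j)\,K_1.$$
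In each term of $\mathcal A'_j$, the four fields are far from each other and from the other annuli. By Lemma 5.1, we may replace $\mathcal A'_j$ by $\mathcal A_j/16$. By Lemma 5.2, $\mathcal A\equiv E^2+\mathcal C-\mathcal B$. Up to a negligible error, we obtain
$$\|\Psi\|_2^2=\prod_j\Big(\tfrac1{16}E_j^2+\tfrac1{16}(\mathcal C_j-\mathcal B_j)+\mathcal B'_j\Big)K_1.$$

Every term of this product that contains some $E_j^2$ vanishes. To see this, use (5.6) with $W=1$ and $f=h_j\tau_3$. The bracket with $f$ annihilates $E_j$. It annihilates the factors in the outer annuli, where $f=0$. It also annihilates the factors in the inner annuli, because there $f=\tau_3$ and these factors are invariant under constant $\tau_3$-rotations.

Lemmas 5.2 and 5.3, together with (5.5), now show that $\|\Psi\|_2^2\le(C/J)^n$ up to a negligible error.

The function $\Phi$ has period $4\pi$, so its oscillation is at most $(4\pi)^n\sup|\Phi^{(n)}|$. By (5.11), it is at most $(C/J)^{n/2}$ plus a negligible quantity. Since $n\ge c\log R$, we can choose $J$ so that $(C/J)^{n/2}\le R^{-p}$. This proves Proposition 3.2. ∎

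### 5.5. Proof of Lemma 5.1

We first pass to a finite-dimensional system. In Appendix B we construct a factorization $\mathcal F=\bigotimes_Q\mathcal F_Q$ over the cells, and a finite-rank projection $\Pi=\bigotimes_Q\Pi_Q$, with the following properties. Write $\tilde H[A]=\Pi H[A]\Pi$, acting on the range of $\Pi$, and $\tilde U[A]=Z_b^{-1/2}e^{-\tilde H[A]/2}\Pi$.

**(F1)** If an operator is localized in $O$, its compression by $\Pi$ acts only on cells within distance $C$ of $O$.

**(F2)** The operator $\tilde H[0]$ is a sum of terms of bounded range, with boundedly many terms per cell. Those in $D_{2R}$ have norm at most $CR^{1/8}$.

**(F3)** The operator $\tilde H[A]$ is a quadratic polynomial in $A$. Its first and second derivatives along copies of test fields have norm at most $R^C$, and they act on cells within distance $C$ of the supports of these fields. The second derivative vanishes if the two supports are disjoint.

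**(F4)** If $A$ is real, and is a combination of the fields of a monomial with coefficients in $[-1,1]$, then $\|\tilde U[A]-U[A]\|_2$ is negligible.

Define $\tilde K_W$ using $\tilde U$ in place of $U$. By Lemma A.1 and the min–max principle, (5.2) also holds for $\tilde U$.

Fix a monomial, and regard $K_W-\tilde K_W$ as a function of the coefficients of its fields. It is at most $R^C$ on the polydisc of radius $2$. By (F4), it is negligible on the real cube $[-1,1]^{\deg}$. Let $u'+iu''$ lie in the polydisc of radius $1/2$. Apply the two-constants theorem to the function $z\mapsto(K_W-\tilde K_W)(u'+zu'')$, on the disc $|z|<3$ slit along $[-1,1]$. It shows that the value at $z=i$ is negligible. By Cauchy's estimate, it now suffices to prove the lemma for $\tilde K_W$.

Expand $\tilde U[A]\tilde U[B]$ in a Dyson series around $\tilde H=\tilde H[0]$, on the imaginary time circle $[0,1)$. The two factors occupy the two halves of the circle. By (F3), the derivative along $a$ inserts a single operator $T$, at a time $s$ in one of the halves. The derivatives in $P$ and the compression of $W$ insert operators $W_0,\dots,W_k$, where $k\le4n$, at times $0=s_0\le\dots\le s_k<1$.

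Hence $(\partial_a^1-\partial_a^2)P\tilde K_W$ is a sum of at most $(Cn)^{Cn}$ integrals, over the times $s_i$, of expressions
$$\int_0^1G(s)F(s)\,ds.$$
Here $G=\pm1$ on the two halves, and $F(s)$ is $Z_b^{-1}$ times the trace of the time-ordered product. Put $\Theta=\|T\|\prod_i\|W_i\|$, so that $\Theta\le R^{Cn}$.

We use the Lieb–Robinson bound [17, 19] in the following form. Suppose that $T$ acts on $S$ cells, that $W'$ acts at distance at least $d$ from them, and that the terms of $\tilde H$ within distance $d$ of these cells have norm at most $h_0$. Then
$$\|[e^{it\tilde H}Te^{-it\tilde H},W']\|\le CS\,\|T\|\|W'\|\,\frac{(Ch_0|t|)^{\nu}}{\nu!},\qquad\nu=\lfloor cd\rfloor.$$
We have $S\le CR^2$, $h_0\le CR^{1/8}$, and we may take $d$ of order $c_J\sqrt R$. For $|t|\le t_0:=R^{1/8}$, the right-hand side is therefore at most $\epsilon\|T\|\|W'\|$, where $\epsilon=e^{-R^{1/4}}$.

On each interval between consecutive times $s_i$, the function $F$ extends holomorphically to the vertical strip above that interval. Hölder's inequality for traces and $\operatorname{Tr}e^{-\tilde H}\le Z_b$ bound the extension by $\Theta$. At the point $s_i+it$, the two adjacent extensions differ by the same trace with a commutator of $W_i$ and the evolved $T$. So they differ by at most $\epsilon\Theta$ if $|t|\le t_0$. By cyclicity, this also holds at $s_0=0$.

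For an integer $l\ne0$, shift the contour in $\hat F(l)=\int_0^1e^{2\pi ils}F(s)\,ds$ to the line $\operatorname{Im}s=t_0\operatorname{sgn}l$. This gives
$$|\hat F(l)|\le\Theta\big((k+1)\epsilon/|l|+e^{-2\pi|l|t_0}\big).$$
Since $\hat G(0)=0$ and $|\hat G(l)|\le1/|l|$, Parseval's identity yields $|\int GF|\le C\Theta e^{-R^{1/8}}$. As $n\le\log R$, the sum of all terms is negligible. ∎

## Appendix A. A priori bounds

We first record a standard singular value estimate.

**Lemma A.1.** *Let $H_0$ be self-adjoint and bounded below, with compact resolvent. Let $U(t)$ be bounded operators with $U(0)=1$. Suppose that, for $\psi$ in a dense subspace, $\frac d{dt}U(t)\psi=-G_tU(t)\psi$, where $\operatorname{Re}G_t\ge H_0$ as forms. Then the Schatten norms satisfy $\|U(t)\|_q^q\le\operatorname{Tr}e^{-qtH_0}$ for $q\ge1$.*

*Proof.* Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H_0$. Differentiating the squared norm of an evolved $k$-fold antisymmetric tensor gives
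$$\|\textstyle\bigwedge^kU(t)\|\le e^{-t(\lambda_1+\dots+\lambda_k)}.$$
So the singular values of $U(t)$ are weakly log-majorized by the numbers $e^{-t\lambda_i}$. The claim follows from Weyl's majorization theorem [4]. ∎

We apply this lemma in each sector of fixed particle number. Bounds of the type in Lemma 3.1 go back to Park [23]. The following proof uses a version of the energy–entropy balance inequality [8].

*Proof of Lemma 3.1.* (1) We omit the superscript $w$. Let $\varrho_*=\sup_x\gamma(x,x)$, which is finite by superstability. Then $0\le\gamma\le\varrho_*$. Define
$$\Xi(x',x)=\sum_{\alpha,\alpha'}\int dy\,v(x-y)\,\langle a_\alpha^*(x')a_{\alpha'}^*(y)a_{\alpha'}(y)a_\alpha(x)\rangle.$$
Its path representation is that of $\gamma(x',x)$, with the extra factor $\sum_zv(x-z)$. The sum is over all vertices other than the endpoints of the open path. In particular, $\Xi\ge0$.

In a path from $x$ to $x$, discard the interactions of the first strand. Since $v\ge0$, this increases the weight. Treating paths of duration one separately, we get
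$$\gamma(x,x)\le C+C\int p_1(x-x')\,\gamma(x',x)\,dx',\tag{A.1}$$
$$\Xi(x,x)\le C\varrho_*+C\int p_1(x-x')\,\Xi(x',x)\,dx'.\tag{A.2}$$

Expanding in eigenvectors of $H$ and using $s\le e^s-1$ gives
$$\langle T^*[T,H]\rangle\le\langle TT^*\rangle-\langle T^*T\rangle.$$
Take $T=a_\alpha(u)$, where $u$ is the periodization of $(1+|x-z|^2)^{-2}$. The right-hand side is then $\|u\|_{L^2}^2$. Since $|\Delta u|\le Cu$, summing over $\alpha$ gives
$$\iint u(x')\,u(x)\,\Xi(x',x)\,dx'\,dx\le C(1+\varrho_*).$$

Let $O$ be a square of small fixed side centred at $z$, such that $v(x-y)\ge c$ on $O\times O$. We have $1_O(x)p_1(x-x')\le Cu(x)u(x')$. Hence (A.2) implies
$$c\,\langle\mathcal N(O)(\mathcal N(O)-1)\rangle\le\int_O\Xi(x,x)\,dx\le C(1+\varrho_*).$$
Thus $\langle\mathcal N(O)\rangle\le C(1+\varrho_*)^{1/2}$, uniformly in $z$. Insert $\gamma(x',x)\le\varrho_*^{1/2}\gamma(x',x')^{1/2}$ into (A.1). This gives
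$$\varrho_*\le C+C\varrho_*^{1/2}(1+\varrho_*)^{1/4},$$
and so $\varrho_*\le C$.

(2) Differentiate $\log Z$ along the segment from $w$ to $w'$, and use (1).

(3) Choose a smooth bump function $f\ge0$ of bounded support, with $f\ge c$ on $Q$ and $\varphi:=f+|\nabla f|^2/2\le1$. For $0\le t\le1$, the operators $e^{t\,\mathrm d\Gamma(f)}e^{-tH}$ satisfy the hypotheses of Lemma A.1 with $H_0=H-\mathrm d\Gamma(\varphi)$. Hence $\operatorname{Tr}(e^{\mathrm d\Gamma(f)}e^{-H})\le\operatorname{Tr}e^{-H_0}$, and (2) applies.

(4) Discard the interactions of the strand in question, as in (A.1). Then use (1) and the Gaussian tail of the diameter of a Brownian path. ∎

## Appendix B. Finite-dimensional approximation

### B.1. The projection

We use the local cosine basis of Coifman and Meyer [6]. In one dimension, with cells of unit length, it consists of the functions
$$\sqrt2\,\vartheta(x-k)\cos\big(\pi(l+\tfrac12)(x-k)\big),\qquad k\in\mathbb Z,\quad l\ge0,$$
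for a suitable $\vartheta\in C_c^\infty(-\frac12,\frac32)$. Scale these functions, periodize them, and take tensor products, including the species index. This gives an orthonormal basis of $L^2(\Lambda;\mathbb C^N)$ whose elements are labelled by a cell $Q$, a frequency $l\in\mathbb N^2$ and a species. Each is supported in $Q$ and the eight adjacent cells. Let $\mathcal F_Q$ be the Fock space over the span of the basis functions labelled by $Q$.

Put $d_Q=R+\operatorname{dist}(0,Q)$. Let $\Pi_Q$ project onto the states of $\mathcal F_Q$ with at most $d_Q^\varepsilon$ particles, all in modes with $|l|\le d_Q^\varepsilon$.

Property (F1) follows from the supports of the basis functions. In this basis, the matrix elements of $H[A]$ connect only nearby cells, and they grow at most quadratically in the frequencies. So the compressed terms near $Q$ have norm at most $Cd_Q^{C_0\varepsilon}$, with an absolute constant $C_0$. Taking $\varepsilon=1/(8C_0)$ gives (F2) and (F3).

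It remains to prove (F4). For the rest of this appendix, $A$ is real and has derivatives of each order bounded independently of $R$. The fields in (F4) have this property.

### B.2. Regularity of the Gibbs state

**Lemma B.1.** *For every $q$, we have $\operatorname{Tr}\big((1-\Pi_Q)e^{-H[A]}\big)\le C_qd_Q^{-q}Z_b$.*

*Proof.* The factorial moments of the particle number in $\mathcal F_Q$ are bounded by those of the particle number in the nine cells around $Q$. By (5.1) and Lemma 3.1(3), the cutoff on the particle number causes an error of the required size.

It therefore suffices to prove, for a basis function $u$ of frequency $l$ and species $\alpha$, that
$$\operatorname{Tr}\big(e^{-H[A]}a^*(u)a(u)\big)\le C_q(1+|l|)^{-q}Z_b.$$
The left-hand side is the integral of $u$ against
$$G(x)=\operatorname{Tr}\big(e^{-H[A]}a^*(u)a_\alpha(x)\big).$$
After integrating by parts in the cosines, we need only show that all derivatives of $G$ are $O(Z_b)$.

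In the path representation of $G(x)$, single out the strand $\omega$ that starts at $x$, and lift it to $\mathbb R^2$. Then
$$G(x)=\mathsf E_x\Big[T(\omega)\int e^{-V(\omega,\mathcal X)}\,\lambda_{\omega(1)}(d\mathcal X)\Big]_\alpha.$$
Here $\mathsf E_x$ refers to free Brownian motion. The matrix $T(\omega)$ is the transport along $\omega$, including the Zeeman factor and $e^\mu$. The vector-valued measure $\lambda_{x'}$ describes the remaining strands $\mathcal X$. For $0\le\varphi\le1$, (5.1) and Lemma 3.1(1, 2) give
$$\int e^{\varphi(\mathcal X)}\,|\lambda_{x'}|(d\mathcal X)\le CZ_b\,e^{C\int\varphi}.\tag{B.1}$$

Put $\omega^\xi(s)=\omega(s)+(1-s)\xi$, which has the same endpoint as $\omega$. By the Cameron–Martin formula, $G(x+\xi)$ is given by the same expectation, with $\omega$ replaced by $\omega^\xi$ and with the extra factor $e^{\xi\cdot(\omega(1)-x)-|\xi|^2/2}$.

We differentiate in $\xi$. The derivatives of $T(\omega^\xi)$ solve linear stochastic differential equations with bounded smooth coefficients, so they have bounded moments of all orders [15]. Derivatives of order $k$ of $e^{-V(\omega^\xi,\mathcal X)}$ are at most $C_k(1+\nu)^k$. Here $\nu$ is the total time spent by $\mathcal X$ in the disc around $x$ of radius
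$$r=C+\sup_s|\omega(s)-x|.$$
Apply (B.1) with $\varphi$ equal to $r^{-2}$ times the indicator of this disc. This gives
$$\int(1+\nu)^k\,d|\lambda_{x'}|\le C_kr^{2k}Z_b.$$
All moments of $r$ are bounded, so Hölder's inequality completes the proof. ∎

### B.3. Proof of (F4)

Write $H'=H[A]$, $Z'=\operatorname{Tr}e^{-H'}$ and $\rho=e^{-H'}/Z'$. Let $\tilde Z$ and $\tilde\rho$ be the corresponding objects for $\tilde H[A]$. We have $\tilde Z\le Z'\le Z_b$.

Fix $q$. If $Z'\le R^{-2q}Z_b$, then both operators in (F4) have Hilbert–Schmidt norm at most $R^{-q}$, and we are done. Otherwise, Lemma B.1 shows that $\operatorname{Tr}\rho(1-\Pi_Q)$ is smaller than any power of $d_Q^{-1}$, with constants depending on $q$. In particular, $\delta=\operatorname{Tr}\rho\,\Pi^\perp$ is negligible, where $\Pi^\perp=1-\Pi$.

The cross term $e=2\operatorname{Re}\operatorname{Tr}(\rho\,\Pi^\perp H'\Pi)$ is negligible too. To see this, write $H'=\sum_QH'_Q$, where $H'_Q$ contains the terms whose rightmost annihilation operator is labelled by $Q$. Then $\|H'_Q\Pi\|\le Cd_Q^C$. The operator $H'_Q$ changes only cells near $Q$, so in $\Pi^\perp H'_Q\Pi$ we may replace $\Pi^\perp$ by $1-\prod_{Q'\text{ near }Q}\Pi_{Q'}$. Cauchy–Schwarz and summation over $Q$ give the claim.

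Let $\mathfrak f(\rho')=\operatorname{Tr}\rho'(H'+\log\rho')$ be the free energy functional. Replacing $\rho$ by $\Pi\rho\Pi+\Pi^\perp\rho\,\Pi^\perp$ does not decrease the entropy, and it changes the energy by $-e$. Apply the Gibbs variational principle to the two blocks separately. This gives
$$\mathfrak f(\rho)+|e|\ge(1-\delta)\,\mathfrak f(\tilde\rho)+\delta\,\mathfrak f(\rho)+\delta\log\delta+(1-\delta)\log(1-\delta).$$
Hence $\mathfrak f(\tilde\rho)-\mathfrak f(\rho)$ is negligible.

This difference equals $\log(Z'/\tilde Z)$, and it also equals the relative entropy of $\tilde\rho$ with respect to $\rho$. By Pinsker's inequality,
$$Z_b^{-1}\big\|e^{-\tilde H[A]}\Pi-e^{-H'}\big\|_1$$
is negligible. Property (F4) now follows from the Powers–Størmer inequality [26], which states that $\|\sqrt S-\sqrt{S'}\|_2^2\le\|S-S'\|_1$ for positive operators $S,S'$. ∎

## References

[1] M. Aizenman, B. Simon, Local Ward identities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

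[2] E. Arias-Castro, E. Candès, H. Helgason, O. Zeitouni, Searching for a trail of evidence in a maze, *Ann. Statist.* 36 (2008).

[3] N. Berger, Y. Peres, Detecting the trail of a random walker in a random scenery, *Electron. J. Probab.* 18 (2013).

[4] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[5] C. Caraci, A. Knowles, A. Ranallo, P. Torres Giesteira, The Euclidean $\phi^4_2$ theory as a limit of an inhomogeneous Bose gas, arXiv:2603.12241.

[6] R. Coifman, Y. Meyer, Remarques sur l'analyse de Fourier à fenêtre, *C. R. Acad. Sci. Paris* 312 (1991).

[7] J. Ding, F. Huang, P. Yang, Exponential decay for the two-dimensional Heisenberg model, arXiv:2611.04908.

[8] M. Fannes, A. Verbeure, Correlation inequalities and equilibrium states, *Comm. Math. Phys.* 55 (1977).

[9] J. Fröhlich, A. Knowles, B. Schlein, V. Sohinger, The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas, arXiv:2201.07632.

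[10] J. Fröhlich, T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, *Comm. Math. Phys.* 81 (1981).

[11] J. Ginibre, Some applications of functional integration in statistical mechanics, in *Statistical Mechanics and Quantum Field Theory* (Les Houches 1970), Gordon and Breach, 1971.

[12] M. Hastings, Decay of correlations in Fermi systems at nonzero temperature, *Phys. Rev. Lett.* 93 (2004).

[13] P. Hohenberg, Existence of long-range order in one and two dimensions, *Phys. Rev.* 158 (1967).

[14] T. Koma, H. Tasaki, Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models, *Phys. Rev. Lett.* 68 (1992).

[15] H. Kunita, *Stochastic Flows and Stochastic Differential Equations*, Cambridge University Press, 1990.

[16] H. Liang, An upper-symbol approach to $\Phi^4_d$ limits of Bose gases, arXiv:2609.26518.

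[17] E. Lieb, D. Robinson, The finite group velocity of quantum spin systems, *Comm. Math. Phys.* 28 (1972).

[18] O. McBryan, T. Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, *Comm. Math. Phys.* 53 (1977).

[19] B. Nachtergaele, R. Sims, Lieb–Robinson bounds and the exponential clustering theorem, *Comm. Math. Phys.* 265 (2006).

[20] P. T. Nam, R. Zhu, X. Zhu, $\Phi^4_3$ theory from many-body quantum Gibbs states, arXiv:2502.04884.

[21] OpenAI, Exponential decay in two-dimensional classical $O(n)$ models, preprint, September 2026, github.com/openai/math.

[22] M. Oshikawa, Faster-than-power-law decay of order parameter correlations in the two-dimensional $RP^2$ model: a rigorous result by vibe-proving, arXiv:2610.41256.

[23] Y. M. Park, Quantum statistical mechanics for superstable interactions: Bose–Einstein statistics, *J. Stat. Phys.* 40 (1985).

[24] E. Pollock, D. Ceperley, Path-integral computation of superfluid densities, *Phys. Rev. B* 36 (1987).

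[25] A. Polyakov, Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang–Mills fields, *Phys. Lett. B* 59 (1975).

[26] R. Powers, E. Størmer, Free states of the canonical anticommutation relations, *Comm. Math. Phys.* 16 (1970).

[27] R. Seiringer, D. Ueltschi, Rigorous upper bound on the critical temperature of dilute Bose gases, *Phys. Rev. B* 80 (2009).
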